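\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\Riem}{\mathcal{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}

\title[Uniform Ricci pinching]{Uniform Ricci Pinching in the Space of Positive Scalar Curvature Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every metric of positive scalar curvature on a closed manifold of dimension $n\geq3$ is isotopic to one whose Ricci tensor is bounded, at every point, by $C_n$ times its scalar curvature. The constant depends on the dimension alone. Nothing is assumed about the topology of the manifold or the origin of the metric, and any compact symmetry group can be preserved. We prove the same for metrics on a manifold with boundary which extend a fixed boundary metric as a product. There the constant depends only on the boundary metric.
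\end{abstract}
\maketitle

\section{Introduction}

Let $\Riem^+(M)$ be the space of metrics of positive scalar curvature (psc-metrics) on a closed manifold $M$. Index theory shows that this space is often complicated \cite{BERW}, and surgery allows it to be compared with the corresponding space for other manifolds. Walsh \cite{Walsh} carried the comparison over to a compact manifold $W$ with boundary $X$. He works with the space $\Riem^+(W,X)_g$ of psc-metrics which equal $g+dt^2$ on a fixed collar, and asks when it is non-empty and what its topology is.

These methods say little about an \emph{arbitrary} psc-metric. In dimension three, Ricci flow deforms every such metric to a standard one \cite{Marques,BK}. In higher dimensions it is unknown whether every path component of $\Riem^+(S^n)$ can be reached by the familiar constructions, and so whether every component contains a metric with any better curvature property. In this paper we show that each component, on every manifold, contains a metric whose scalar curvature controls its whole Ricci tensor.

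Write $s_g$ for the scalar curvature. A metric is \emph{$C$-pinched} if
$$|\Ric_g|\leq C\,s_g\quad\text{at every point.}$$
Two psc-metrics are \emph{isotopic} if a path of psc-metrics joins them.

\subsection{Results}\mbox{}

\medskip
\noindent{\bf Theorem A.} {\em For each $n\geq3$ there is a constant $C_n$ with the following property. Let $g_0$ be a psc-metric on a closed connected $n$-manifold $M$, invariant under a compact Lie group $G$. Then $g_0$ is isotopic, through $G$-invariant psc-metrics, to a metric $g$ such that
\begin{enumerate}
\item[(i.)] $g$ is $C_n$-pinched;
\item[(ii.)] $s_g\cdot g\geq C_n^{-1}(\min s_{g_0})\,g_0$.
\end{enumerate}
In particular, every path component of $\Riem^+(M)$ contains a $C_n$-pinched metric.}

\medskip
Part (ii.) says that the manifold does not become small when lengths are measured in units of scalar curvature.

\medskip
\noindent{\bf Theorem B.} {\em Let $X$ be a closed manifold of dimension at least two and let $g\in\Riem^+(X)$. There is a constant $C_g$ such that, for every compact connected $W$ with $\partial W=X$, every path component of $\Riem^+(W,X)_g$ contains a $C_g$-pinched metric.}

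\medskip
\noindent{\bf Corollary C.} {\em Let $W$ be a compact connected $n$-manifold, $n\geq 3$, carrying a psc-metric whose boundary has non-negative mean curvature. Then $W$ carries a $C_n$-pinched psc-metric with totally geodesic boundary.}

\medskip
Labbi \cite{Labbi} defines $\mathrm{Ein}(M)$ as the supremum of the numbers $k>0$ for which some psc-metric has $s_g\,g-k\,\Ric_g>0$. It is zero if there is no psc-metric.

\medskip
\noindent{\bf Corollary D.} {\em A closed connected $n$-manifold $M$, $n\geq3$, has a metric with $s_g\geq0$ if and only if it has one with $|\Ric_g|\leq C_ns_g$. Moreover, either $\mathrm{Ein}(M)=0$ or $\mathrm{Ein}(M)\geq1/C_n$.}

\subsection{Background}
The starting point is an observation of Bourguignon (see \cite{KW} and \cite[Chapter 4]{Besse}). A metric with $s\geq0$ can be deformed to a psc-metric unless it is Ricci flat, by moving in the direction $-\Ric$ and then changing conformally. Theorem A is a uniform, pointwise form of this principle. It is also a counterpart to Lohkamp's theorem \cite{Lohkamp} that every manifold of dimension $n\geq 3$ has a metric with Ricci curvature between two negative constants depending on $n$.

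Some cases were accessible before. Pinching with a large constant is preserved by surgery in codimension at least three, by Hoelzel's theorem \cite{Hoelzel}; see also \cite{Wolfson,Labbi}. One can deduce from this and \cite{GL,Stolz} that a simply connected psc-manifold of dimension at least five has \emph{some} pinched metric. With \cite{Marques} one obtains pinched metrics in every component for orientable $3$-manifolds. Both arguments rest on a classification. As far as we know, even the existence of one $C_n$-pinched metric is new in dimension four and for general fundamental groups. The statement about all components appears to be new for every $S^n$ with $n\geq4$.

The closest analytic estimate we know is Wang's \cite{Wang}. It bounds $|\Ric|^2$ along a Ricci flow by the product of scalar curvature and full curvature. The recent deformations of \cite{OAI1,OAI2} apply to arbitrary psc-metrics, but their purpose is to enlarge distances. The paper \cite{AFH} compares $\Riem^+(M)$ with spaces defined by weaker, spectral conditions.

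Our proof has two stages. In section \ref{weak} we repeat Bourguignon's deformation locally, requiring the scalar curvature to pay for any loss of regularity. The price rises so quickly that the process stops before a singularity can form. When it stops, the Ricci tensor is bounded by the price in a distributional sense, and the price \emph{is} the scalar curvature. Penalising a scalar curvature functional to obtain regularity is an idea used by Anderson in dimension three \cite{Anderson}. In section \ref{strong} we turn the distributional bound into a pointwise one. This matters where the metric is nearly Ricci flat, since the scalar curvature available there may be arbitrarily small compared with the full curvature.

We do not determine the homotopy type of any of these spaces. Our argument treats one metric at a time, and gives no information on higher homotopy groups or on isotopy through pinched metrics. The constant $C_n$ is large. In particular we do not show that positive scalar curvature implies $(n-1)$-positive Ricci curvature in the sense of \cite{Wolfson}.

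\section{Preliminary Details}

Until section \ref{bdy}, $M$ and $G$ are as in Theorem A. Metrics are smooth and $G$-invariant, and $G$ carries its Haar probability measure. We write $\Delta=\dv\nabla$. The letters $C$ and $c$ denote positive constants depending only on $n$, unless we say otherwise.

\subsection{Conformal classes}
Put $a=4(n-1)/(n-2)$ and $L_\gamma=-a\Delta_\gamma+s_\gamma$. The metric $g=u^{4/(n-2)}\gamma$ has $s_g=u^{-(n+2)/(n-2)}L_\gamma u$. The following is standard; compare \cite{AB}.

\begin{lemma}\label{conf}
Let $\gamma_\tau$, $\tau\in[0,1]$, be a path of metrics with $L_{\gamma_\tau}>0$. Then any psc-metric conformal to $\gamma_0$ is isotopic to any psc-metric conformal to $\gamma_1$.
\end{lemma}
\begin{proof}
The function $L_{\gamma_\tau}^{-1}1$ is positive, invariant and continuous in $\tau$. For fixed $\gamma$, the invariant functions $u>0$ with $L_\gamma u>0$ form a convex set.
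\end{proof}

\subsection{Scales}
Let $B_b\subset\R^n$ be the open ball of radius $b$, and let $e$ be the Euclidean metric. Fix the H\"older exponent
$$K=7n+300+\tfrac12 .$$
As $K$ is not an integer, Schauder estimates hold in $C^K$. The next definition is a variant of the norms of \cite[Chapter 11]{Petersen}.

\begin{definition}
A positive invariant function $r$ is a \emph{scale} for $\gamma$ if:
\begin{enumerate}
\item[(S1)] $|r(x)-r(y)|\leq d_\gamma(x,y)/100$;
\item[(S2)] for every $x$ there is a smooth embedding $\phi_x:B_1\to M$ with $\phi_x(0)=x$, such that $\gamma_x=r(x)^{-2}\phi_x^*\gamma$ satisfies $\gamma_x(0)=e$ and $\|\partial\gamma_x\|_{C^{K-1}(B_1)}\leq\epsilon_n$.
\end{enumerate}
We call $\phi_x$ a \emph{chart at $x$}.
\end{definition}

We take $\epsilon_n$ so small that the following hold: $0.99e\leq\gamma_x\leq1.01e$; points of $B_{1/2}$ have injectivity radius at least $1/10$; and the Dirichlet problem for the Lichnerowicz Laplacian on $B_{1/2}$ is coercive. Every small constant is a scale for a given metric.

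Overlapping charts have comparable values of $r$. The transformation law for Christoffel symbols bounds the transition maps in $C^{K+1}$. So $C^j$-norms of tensors, for $j\leq K$, are comparable in overlapping charts. If $\sigma\in G$, then $\sigma\circ\phi_x$ is a chart at $\sigma x$. Hence averaging over $G$ preserves estimates stated in charts.

\subsection{Weakly pinched metrics}
Let $\rho$ be a scale for $g$. For a tensor $T$ in the chart at $x$, and $0<j\leq K$, put
$$\|T\|_{-j}=\sup\Big\{\int\langle T,f\rangle_{g_x}\,dv_{g_x}\ :\ f\in C^\infty_c(B_{1/2}),\ \|f\|_{C^j}\leq1\Big\}.$$

\begin{definition}
A psc-metric $g$ is \emph{weakly $\Lambda$-pinched} if it has a smooth scale $\rho$ such that, with $\eta=\rho^2s_g$, the chart at each point $x$ satisfies
$$\|d\log\rho\|_{C^{K-3}}+\|d\log\eta\|_{C^{K-3}}\leq\Lambda,\qquad \|\Ric_g\|_{-K}\leq\Lambda\,\eta(x).$$
\end{definition}

Thus $\eta(x)$ is the scalar curvature of $g_x$ at the origin. By (S2), $\eta\leq C$.

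\section{Constructing Weakly Pinched Metrics}\label{weak}

\subsection{Admissible pairs}
Fix the psc-metric $g_0$ and a constant scale $r_0\leq10^{-3}$ for it. An \emph{admissible pair} $(\gamma,r)$ consists of a metric $\gamma$ and a scale $r$ for $\gamma$ such that
\begin{equation}\label{tether}
(r/r_0)\,g_0\leq\gamma\leq(r_0/r)\,g_0 .
\end{equation}
In particular $r\leq r_0$. Let $q>2$ be an exponent depending only on $n$, to be chosen in Lemma \ref{tail}. Fix a smooth function $\vartheta:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,1/100]$. Define
\begin{equation}\label{V}
V(z)=\int_M\vartheta\big(d_\gamma(z,y)/r(y)\big)\,r(y)^{-q-n}\,dv_\gamma(y).
\end{equation}
This is smooth and invariant, and $cr^{-q}\leq V\leq Cr^{-q}$. In charts the exponential map is bounded in $C^{K-3/2}$. So $r(x)^qV$ is bounded in $C^{K-2}$ on $B_{3/4}$ in the chart at $x$.

Let $\delta=\delta(\gamma,r)$ be the first eigenvalue of
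$$L_\gamma u=\delta Vu,$$
and let $u>0$ be the eigenfunction with $\max u=1$. It is invariant. Put $\delta_0=\delta(g_0,r_0)$, so that $\delta_0\geq c\,r_0^q\min s_{g_0}$. We consider only pairs with $\delta\geq\delta_0$. The metric $g=u^{4/(n-2)}\gamma$ then satisfies
\begin{equation}\label{phys}
s_g=\delta Vu^{-4/(n-2)}>0 .
\end{equation}

Testing the Rayleigh quotient with a bump function in a chart gives
\begin{equation}\label{apriori}
\delta\,r^{2-q}\leq C .
\end{equation}
So the equation for $u$ has coefficients bounded in $C^{K-2}$ in each chart. By the Harnack inequality and Schauder estimates,
\begin{equation}\label{harnack}
\|\log(u/u(x))\|_{C^K(B_{3/4})}\leq C .
\end{equation}

Inequality (\ref{apriori}) also bounds $\delta$ above and $r$ below in terms of $g_0$ and $r_0$. By (\ref{tether}), all the metrics $\gamma$ are then uniformly equivalent to $g_0$, and by (\ref{harnack}) the functions $u$ are uniformly bounded below. We write $C',c'$ for positive constants which may depend on $g_0$ and $r_0$ but not on the pair.

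\subsection{A weighted volume estimate}
Lowering $r$ near a point $x$ may force us to lower it elsewhere, in order to keep (S1). We need to know that this is cheap.

Let $Z$ be the set of endpoints of unit speed paths $\alpha:[0,l]\to(M,\gamma)$ with
$$\alpha(0)=x,\qquad r(\alpha(\ell))\geq(r(x)+\ell)/1000\quad\text{for all }\ell.$$
It contains the closed ball $B$ of radius $3r(x)$ about $x$. Let $Z'=\bigcup_{y\in Z}B(y,r(y))$.

\begin{lemma}\label{tail}
If $q=q(n)$ is large enough, then
$$\int_{Z'}r^{-q}u^2\,dv_\gamma\leq C\,r(x)^{n-q}u(x)^2 .$$
\end{lemma}
\begin{proof}
In this proof $C_0$ denotes constants that do not depend on $q$. A \emph{step} is a move from a point $y$ to a point of $B(y,r(y)/10)$. A ball $B(y,r(y)/4)$ is covered by $C_0$ balls $B(y',r(y')/10)$, and a step changes $r$ by a factor less than $2$. By induction, the points reachable from $x$ in $N$ steps have volume at most $C_0^Nr(x)^n$.

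Let $\bar u(y)$ be the infimum of $u$ on $\phi_y(B_{1/2})$. We have $L_\gamma u\geq0$ and $|s_\gamma|\leq C_0r^{-2}$. The weak Harnack inequality \cite[Theorem 8.18]{GT} therefore bounds the mean of $u$ on $\phi_y(B_{1/4})$ by $C_0\bar u(y)$. If $y'$ is one step from $y$, then $\phi_y(B_{1/4})\subset\phi_{y'}(B_{1/2})$, so $\bar u(y')\leq C_0\bar u(y)$. Also $\bar u\leq u\leq C\bar u$ by (\ref{harnack}).

Suppose that $z\in Z'$ arises from a path with $2^j\leq1+l/r(x)<2^{j+1}$. Then $r(z)\geq2^jr(x)/2000$. Since $\int_\alpha r^{-1}\leq1000\log(1+l/r(x))$, the point $z$ can be reached in $C_0(j+1)$ steps. These points therefore contribute at most
$$C\,C_0^{\,j}\,2^{-jq}\,r(x)^{n-q}u(x)^2$$
to the integral. Choose $q$ so that the series converges.
\end{proof}

For use in section \ref{bdy}, we take $q$ so large that the lemma still holds when both sides carry a weight which changes by a factor at most $3$ in each step.

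\subsection{Deforming an admissible pair}
A \emph{unit variation at $x$} is a smooth symmetric $2$-tensor $h$, supported in $\phi_x(B_{1/2})$, with $\|r(x)^{-2}\phi_x^*h\|_{C^K}\leq1$. Let $\bar h$ be its average over $G$, and put $\gamma_\tau=\gamma+\tau\bar h$.

\begin{lemma}\label{move}
For $0\leq\tau\leq c$ there is a function $r_\tau$ such that $(\gamma_\tau,r_\tau)$ is admissible, and its potential $V_\tau$ satisfies
$$|V_\tau-V|\leq C\tau r^{-q},\qquad \int_M|V_\tau-V|\,u^2\,dv_\gamma\leq C_1\tau\,r(x)^{n-q}u(x)^2 ,$$
where $C_1$ depends only on $n$.
\end{lemma}
\begin{proof}
For a set $Y$, let $\theta_Y(y)$ be the measure of $\{\sigma\in G:\sigma y\in Y\}$. If $\sigma^*h$ is non-zero somewhere on the chart at $y$, then $\sigma y\in B$. So $\bar h$ has rescaled $C^K$-norm at most $C\theta_B(y)$ in that chart. With $d_\tau$ the distance for $\gamma_\tau$, and $A$ a large dimensional constant, set
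$$r_\tau(z)=\min_{y\in M}\Big\{\big(1-A\tau\theta_B(y)\big)r(y)+\tfrac1{100}d_\tau(y,z)\Big\}.$$
The minimum exists because $\theta_B$ is upper semicontinuous. The function $r_\tau$ is invariant and satisfies (S1) for $\gamma_\tau$. Also $r_\tau\leq(1-A\tau\theta_B)r$, which gives (\ref{tether}) when $A$ is large.

For (S2), put $\lambda=r_\tau(y)/r(y)$. Precompose $\phi_y$ with $\lambda$ times a linear map within $C\tau\theta_B(y)$ of the identity, chosen to normalise the metric at $0$. The norm in (S2) becomes at most
$$\lambda\big(1+C\tau\theta_B(y)\big)\big(\epsilon_n+C\tau\theta_B(y)\big).$$
For large $A$ this is at most $\epsilon_n$, and the linear map takes $B_1$ into itself. So the pair is admissible.

We claim that
\begin{equation}\label{drop}
0\leq r-r_\tau\leq C\tau\,r(x)\,\theta_Z .
\end{equation}
Fix $z$. Let $y$ attain the minimum and let $\alpha$ be a minimising $\gamma_\tau$-geodesic from $y$ to $z$. By (S1) for $r$,
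$$r(z)-r_\tau(z)\leq A\tau\theta_B(y)r(y)+C\tau\int_\alpha\theta_B .$$
Write the right side as an integral over $\sigma\in G$. Only those $\sigma$ for which $\sigma\alpha$ meets $B$ contribute. Each contributes at most $C\tau r(x)$, since $\sigma\alpha$ is minimising.

It remains to see that $\sigma z\in Z$ for such $\sigma$. By the choice of $y$, the function $r_\tau$ increases at the rate $1/100$ along $\alpha$. So at distance $\ell$ beyond a point of $\sigma\alpha\cap B$ we have $r\geq r_\tau\geq\ell/100$. If $\ell\leq r(x)$ we also have $r\geq0.9r(x)$, by (S1). Joining $x$ to that point by a geodesic and then following $\sigma\alpha$ gives a path as in the definition of $Z$. This proves (\ref{drop}).

On $Z$ we have $r\geq r(x)/1000$, so $r-r_\tau\leq C\tau r\theta_Z$. In (\ref{V}), the distance, the volume element and $r(y)$ therefore change by factors $1+O(\tau\theta_{Z'}(z))$. Hence $|V_\tau-V|\leq C\tau r^{-q}\theta_{Z'}$. Since $r$, $u$ and $\gamma$ are invariant, the integral estimate follows from Lemma \ref{tail}.
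\end{proof}

\subsection{Termination}

\begin{proposition}\label{stageone}
There is a constant $\Lambda=\Lambda(n)$ such that $g_0$ is isotopic to a weakly $\Lambda$-pinched metric $g$ with $s_g\cdot g\geq c\,(\min s_{g_0})\,g_0$.
\end{proposition}
\begin{proof}
Let $(\gamma,r)$ be admissible with $\delta\geq\delta_0$, and let $g=u^{4/(n-2)}\gamma$. Consider the condition that for every $x$ and every unit variation $h$ at $x$,
\begin{equation}\label{critical}
\Big|\int_M\big\langle\Ric_g,u^{4/(n-2)}h\big\rangle_g\,dv_g\Big|\leq(C_1+1)\,\delta\,r(x)^{n-q}u(x)^2 .
\end{equation}
Suppose it fails for $x$ and $h$. Changing the sign of $h$ if necessary, assume that the integral is negative. Apply Lemma \ref{move}, and put
$$g_\tau=u^{4/(n-2)}\gamma_\tau,\qquad E_\tau=s_{g_\tau}-\delta u^{-4/(n-2)}V_\tau .$$
By (\ref{phys}), $E_0=0$, and so $|E_\tau|\leq C'\tau$. The first variation of scalar curvature is a divergence minus the pairing with $\Ric$. Since $\Ric_g$ is invariant, $h$ and $\bar h$ have the same pairing with it. Thus
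$$\int_ME_\tau\,dv_{g_\tau}\geq\tau\,\delta\,r(x)^{n-q}u(x)^2-C'\tau^2\geq c'\tau$$
for $\tau\leq\tau_0$, where $\tau_0>0$ does not depend on the pair.

Write a function $f$ as its mean $\bar f$ plus a function $f_0$ of mean zero. The metrics $g_\tau$ satisfy a uniform Poincar\'e inequality. After decreasing $\tau_0$, we obtain
$$\int\big(a|df|^2+E_\tau f^2\big)dv_{g_\tau}\geq c'\|f_0\|_2^2+c'\tau\bar f^2-C'\tau\big(|\bar f|\,\|f_0\|_2+\|f_0\|_2^2\big)\geq c'\tau\|f\|_2^2 .$$
By conformal covariance of $L$, this gives $\delta(\gamma_\tau,r_\tau)\geq\delta+c'\tau$ for $0\leq\tau\leq\tau_0$.

So whenever (\ref{critical}) fails, we can increase $\delta$ by a fixed amount along a path of metrics with $L>0$. But $\delta$ is bounded above. Starting from $(g_0,r_0)$, we reach a pair satisfying (\ref{critical}) after finitely many moves. By Lemma \ref{conf}, its metric $g$ is isotopic to $g_0$. By (\ref{phys}) and (\ref{tether}),
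$$s_g\cdot g=\delta V\gamma\geq c\,\delta_0r_0^{-q}g_0\geq c\,(\min s_{g_0})\,g_0 .$$

Finally put $\rho=c_1V^{-1/q}u^{2/(n-2)}$, for a small dimensional constant $c_1$. By (\ref{harnack}) and the bounds on $V$, this is a smooth scale for $g$. Its charts are restrictions of the $\phi_x$ to balls of radius comparable to $c_1$. We have $\eta=c_1^2\delta V^{1-2/q}$, so $d\log\rho$ and $d\log\eta$ are bounded in $C^{K-3}$. The right side of (\ref{critical}) is comparable to $\eta(x)\rho(x)^{n-2}$. After rescaling by $\rho(x)$, that inequality reads $\|\Ric_g\|_{-K}\leq C\eta(x)$.
\end{proof}

\section{From Weak to Pointwise Pinching}\label{strong}

Throughout this section $g$ is weakly $\Lambda$-pinched, with scale $\rho$. Constants may depend on $n$ and $\Lambda$. Where $\eta$ is not small, pinching is automatic from (S2). We must correct the metric on the remaining set.

\subsection{The statement and first estimates}

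\begin{proposition}\label{stagetwo}
For every sufficiently small $\eta_0>0$, the metric $g$ is isotopic to a metric $g'$ such that
$$g'\geq\tfrac12g,\qquad s_{g'}\geq\tfrac12s_g,\qquad|\Ric_{g'}|\leq C(n,\Lambda,\eta_0)\,s_{g'} .$$
The isotopy is constant on $\{\eta\geq C\eta_0\}$. How small $\eta_0$ must be depends only on $n$ and $\Lambda$.
\end{proposition}

To make an estimate near $x$, we work with $\rho(x)^{-2}g$ in the chart at $x$. All our constructions commute with rescaling and have range a bounded multiple of $\rho$. On that range $\eta$ changes by a bounded factor.

We write $T=O(\eta^b)$ if $\|T\|_{C^j(B_{1/2})}\leq C\eta(x)^b$ for every $x$ under consideration. Here $j=50$ at first, and $j$ may drop when we differentiate. Fewer than thirty derivatives are lost in all. Other norms are shown by a subscript, as in $O_{L^2}$ and $O_{-K}$. The symbol $*$ denotes a bilinear contraction.

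\begin{lemma}\label{interp}
$\Ric=O(\eta^{2/5})$ and $\Ric=O_{H^{-1}}(\eta^{1/2})$.
\end{lemma}
\begin{proof}
Let $T$ be a component of $\Ric$ in a chart, multiplied by a cutoff. It is bounded in $C^{K-2}$, and $|\int Tf|\leq C\eta\|f\|_{C^K}$ for all $f$. So $\|T\|_{H^{-K-n}}\leq C\eta$ and $\|T\|_{H^{K-3}}\leq C$. Interpolation bounds the $H^{n+50}$-norm by $C\eta^b$, where $b=(K-n-53)/(2K+n-3)\geq2/5$.

For the second claim take $f=(1-\Delta_e)^{-1}T$. This is bounded in $C^K$, and $\int Tf=\|T\|_{H^{-1}}^2$.
\end{proof}

The exponent $1/2$ is the source of the difficulty. Terms quadratic in a correction will be of size $\eta$ in the weak norm. This is the size of the scalar curvature, so we will need to know their sign.

Let $P$ be the Lichnerowicz Laplacian on symmetric $2$-tensors, with leading term $\nabla^*\nabla$. Put $Dh=\dv\dv h-\Delta\tr h$. We use the following identities \cite[Chapter 1]{Besse}:
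\begin{gather}
\Ric'(h)=\tfrac12Ph+\mathrm{Sym}\,\nabla\dv h-\tfrac12\nabla^2\tr h,\qquad s'(h)=Dh-\langle\Ric,h\rangle,\label{lin}\\
\tr Ph=-\Delta\tr h,\qquad\dv Ph=\nabla^*\nabla\dv h+\nabla\Ric*h+\Ric*\nabla h.\label{comm}
\end{gather}
Define
$$Hk=Pk-\frac{Dk}{n-1}\,g .$$
Since $D(fg)=-(n-1)\Delta f$, it follows from (\ref{comm}) that
\begin{equation}\label{DH}
DHk=\dv\big(\nabla\Ric*k+\Ric*\nabla k\big).
\end{equation}
Thus corrections of the form $Hk$ barely affect the scalar curvature to first order.

If $\mathcal L$ is $P$, $\nabla^*\nabla$ or $(\nabla^*\nabla)^2$, then on nested domains we have
\begin{equation}\label{interior}
\|\omega\|_{C^j}\leq C\big(\|\mathcal L\omega\|_{C^j}+\|\omega\|_{-K}\big)
\end{equation}
for smooth $\omega$ and $j\leq60$. This is the interior Schauder estimate, with the $C^0$ term absorbed in the usual way by means of $\|\omega\|_{C^0}\leq\epsilon\|\omega\|_{C^1}+C\epsilon^{-K-n}\|\omega\|_{-K}$.

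\subsection{The linear correction}
Choose charts $\phi_i$ with bounded overlap, and a partition of unity $\chi_i$, bounded in $C^K$, with $\chi_i$ supported in $\phi_i(B_{1/8})$. Let $\psi_i$ be a cutoff equal to $1$ on $\phi_i(B_{1/4})$ and supported in $\phi_i(B_{3/8})$. Let $P_i^{-1}$ be the Dirichlet inverse of $P$ on $\phi_i(B_{1/2})$. Define $Q$ to be the average over $G$ of the operator
$$T\longmapsto\sum_i\psi_iP_i^{-1}(\chi_iT).$$

Locally, $Q$ is bounded on $C^j$, from $H^{-1}$ to $H^1$, and from $H^1$ to $H^3$. The operator $P_i^{-1}$ is self-adjoint and gains two H\"older derivatives in the interior, up to order $K$. So, again locally,
$$\|QT\|_{2-K}\leq C\|T\|_{-K},\qquad\|QT\|_{4-K}\leq C\|T\|_{2-K}.$$
We have $PQT=T+ST$, where $ST$ is made up of the terms $[P,\psi_i]P_i^{-1}(\chi_iT)$. These are supported where $P_i^{-1}(\chi_iT)$ is annihilated by $P$. By (\ref{interior}),
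\begin{equation}\label{smoothing}
\|ST\|_{C^{55}}\leq C\|T\|_{-K}
\end{equation}
locally. The same construction for $-\Delta$ on functions gives operators $Q_0$ and $S_0$ with the same properties.

\begin{lemma}\label{linear}
Let $0<b\leq1$. Suppose that on $B(x,20\rho(x))$ a symmetric $2$-tensor $T$ satisfies
$$T=O_{-K}(\eta),\qquad T=O(\eta^b),\qquad\tr T=O(\eta),\qquad\dv T=O(\eta).$$
Put $k=-2Q^2T$. Then near $x$ we have $k=O(\eta^b)$ and $k=O_{4-K}(\eta)$, and each of
$$\dv Hk,\qquad\tr Hk,\qquad PHk+2T,\qquad\Ric'(Hk)+T$$
is $O(\eta+\eta^{b+2/5})$.
\end{lemma}
\begin{proof}
The bounds on $k$ follow from those on $Q$. Put $\kappa=\eta+\eta^{b+2/5}$. By (\ref{smoothing}),
$$P^2k=-2(T+ST+PSQT)=-2T+O(\eta).$$
Take the trace and the divergence, and use (\ref{comm}) and Lemma \ref{interp}. We find that $(\nabla^*\nabla)^2\tr k$ and $(\nabla^*\nabla)^2\dv k$ are $O(\kappa)$. Both $\tr k$ and $\dv k$ are $O_{-K}(\eta)$, so they are $O(\kappa)$ by (\ref{interior}). Hence $Dk=O(\kappa)$ and $Hk=Pk+O(\kappa)$. The remaining claims follow from (\ref{lin}) and (\ref{comm}).
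\end{proof}

\subsection{The first correction}
The lemma applies to $T=\Ric$ with $b=2/5$, since $\dv\Ric=\frac12ds_g$. Put $k=-2Q^2\Ric$ and $h_*=Hk$. By Lemma \ref{interp}, $k=O_{H^3}(\eta^{1/2})$. Interpolating with the weak bound on $k$ gives
$$k=O_{H^2}(\eta^{1/2+\beta}),\qquad\beta=\frac1{2(K+n+3)} .$$

Fix a smooth $\zeta_0:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The function $\zeta=\zeta_0(\eta/\eta_0)$ is bounded in $C^{K-2}$, independently of $\eta_0$. Set
$$h=H(\zeta k).$$
The commutator $[H,\zeta]$ has order one. So $h=O(\eta^{2/5})$, and
\begin{equation}\label{hbounds}
\begin{gathered}
h,\ h_*=O_{H^1}(\eta^{1/2}),\qquad h-\zeta h_*=O_{H^1}(\eta^{1/2+\beta}),\\
h,\ h_*,\ \dv h,\ d\tr h=O_{L^2}(\eta^{1/2+\beta}).
\end{gathered}
\end{equation}
For the last two bounds we used $\dv h_*,\tr h_*=O(\eta^{4/5})$. If $\eta_0$ is small, $g+\tau h$ is a metric for $0\leq\tau\leq1$.

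\begin{lemma}\label{sign}
For $0\leq\tau\leq1$ we have $s_{g+\tau h}=s_g+N+E$, where
$$N=\big(\tfrac12\tau\zeta-\tfrac14\tau^2\zeta^2\big)|\nabla h_*|^2\geq0 .$$
Moreover $N$ and $E$ are $O(\eta^{4/5})$, while $N=O_{L^1}(\eta)$ and $E=O_{-K}(\eta^{1+\beta})$.
\end{lemma}
\begin{proof}
By (\ref{lin}) and (\ref{DH}), every term of $s_{g+\tau h}-s_g$ is at least quadratic in $\Ric$, $k$ and their derivatives. This gives the $O(\eta^{4/5})$ bounds. The $L^1$ bound follows from (\ref{hbounds}).

Write $\equiv$ for equality modulo $O_{-K}(\eta^{1+\beta})$. Terms which are $O(\eta^{6/5})$ are negligible in this sense. So are the following, together with their derivatives up to second order:
\begin{itemize}
\item a product of an $O_{L^2}(\eta^{1/2})$ term and an $O_{L^2}(\eta^{1/2+\beta})$ term;
\item a product of $\Ric$ and an $O_{H^1}(\eta^{1/2+\beta})$ term.
\end{itemize}
In particular $Dh\equiv0$, by (\ref{DH}). Since $Ph_*=-2\Ric+O(\eta^{4/5})$, integration by parts gives
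$$-\langle\Ric,h\rangle\equiv-\zeta\langle\Ric,h_*\rangle\equiv\tfrac12\zeta\langle Ph_*,h_*\rangle\equiv\tfrac12\zeta|\nabla h_*|^2 .$$

For the quadratic terms take $\tau=1$; the general case only inserts factors of $\tau$. Let $A$ be the difference of the connections of $g+h$ and $g$. Then
\begin{equation}\label{ricdiff}
(\Ric_{g+h})_{ij}=\Ric_{ij}+\nabla_lA^l_{ij}-\nabla_iA^l_{lj}+A^l_{lm}A^m_{ij}-A^l_{im}A^m_{lj}.
\end{equation}
Contract with the inverse of $g+h$. Discard cubic terms, divergences of terms $h*\nabla h$, and quadratic terms with a factor $\dv h$ or $d\tr h$. What remains is
$$s_{g+h}-s_g\equiv Dh-\langle\Ric,h\rangle+\nabla_lh^{ij}A^l_{ij}-g^{ij}A^l_{im}A^m_{lj}.$$
Put $Y=\nabla^lh^{ij}\nabla_ih_{jl}$. To second order,
$$\nabla_lh^{ij}A^l_{ij}=Y-\tfrac12|\nabla h|^2,\qquad g^{ij}A^l_{im}A^m_{lj}=\tfrac12Y-\tfrac14|\nabla h|^2 .$$
Integrating by parts twice shows that $Y\equiv|\dv h|^2+\mathrm{Rm}*h*h\equiv0$. So the quadratic terms contribute $-\frac14|\nabla h|^2\equiv-\frac14\zeta^2|\nabla h_*|^2$.
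\end{proof}

Formula (\ref{ricdiff}) also gives
\begin{equation}\label{ricone}
\Ric_{g+h}=O_{-K}(\eta).
\end{equation}
Indeed, $\Ric'(h)$ is a fourth order operator applied to $k=O_{4-K}(\eta)$, and the non-linear terms have weak norm at most $C\|h\|_{H^1}^2$. On the set where $\eta\leq c\eta_0$ we have $\zeta=1$ over the whole range of the construction. There Lemma \ref{linear} gives
\begin{equation}\label{rictwo}
\Ric_{g+h}=O(\eta^{4/5}).
\end{equation}

\subsection{Restoring the scalar curvature}
We now smooth out $N$ and $E$ by a local conformal change. For $N$ we use a form of balayage which preserves its sign.

Work in the chart $\phi_i$. Let $v_i$ solve $-\Delta v_i=\chi_iN$ on $B_{1/2}$ with zero boundary values, and put $\mu_i=\int\chi_iN\leq C\eta$. Standard bounds for the Green function give a constant $c_2>0$ such that $v_i\geq c_2\mu_i$ on $B_{1/4}$, and $v_i\leq c_2\mu_i/3$ within a definite distance of the boundary. Fix a smooth convex function $\Phi$ with $\Phi=0$ on $[0,c_2/3]$ and $\Phi'=1$ on $[2c_2/3,\infty)$. Set $w_i=\mu_i\Phi(v_i/\mu_i)$, or $w_i=0$ if $\mu_i=0$. Then $w_i$ has compact support, and
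$$-\Delta w_i=\chi_iN-\bar N_i,\qquad\bar N_i=\mu_i^{-1}\Phi''(v_i/\mu_i)\,|dv_i|^2\geq0 .$$
On the support of $\bar N_i$ the function $v_i$ is harmonic and $O(\mu_i)$. So $\bar N_i=O(\eta)$. Also $w_i=O(\eta^{4/5})$ and $w_i=O_{L^1}(\eta)$.

Let $w$ be the average over $G$ of $-\frac1{n-1}\big(\sum_iw_i+Q_0E\big)$. Let $\bar N$ be the average of $\sum_i\bar N_i$. Then
$$w=O(\eta^{4/5}),\qquad w=O_{2-K}(\eta),\qquad(n-1)\Delta w=N-\bar N+E+S_0E .$$
By (\ref{smoothing}), $S_0E=O(\eta^{1+\beta})$. The metric $(1+w)(g+\tau h)$ therefore has scalar curvature
\begin{equation}\label{scaltwo}
s_{g+\tau h}-(n-1)\Delta w+O(\eta^{6/5})=s_g+\bar N+O(\eta^{1+\beta}).
\end{equation}
All changes are supported where $\eta\leq C\eta_0$. So for small $\eta_0$ this is at least $\frac34s_g$. The function $w$ depends continuously on $\tau$ and vanishes at $\tau=0$. We have obtained an isotopy from $g$ to the metric $g_2$ given by $\tau=1$.

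\subsection{The second correction}
\begin{proof}[Proof of Proposition \ref{stagetwo}]
Let $T=\Ric_{g_2}$, so that $T=\Ric_{g+h}+\Ric'(wg)+O(\eta^{6/5})$. By (\ref{ricone}), $T=O_{-K}(\eta)$. By (\ref{rictwo}), $T=O(\eta^{4/5})$ where $\eta\leq c\eta_0$. We have $g_2-g=O(\eta^{2/5})$, and $s_{g_2}=O(\eta)$ by (\ref{scaltwo}). So on the same set, the Bianchi identity for $g_2$ gives
$$\tr_gT=s_{g_2}+O(\eta^{6/5})=O(\eta),\qquad\dv_gT=\tfrac12ds_{g_2}+O(\eta^{6/5})=O(\eta).$$
Thus Lemma \ref{linear} applies with $b=4/5$ wherever $\eta\leq C\eta_1$, if $\eta_1$ is a sufficiently small fixed multiple of $\eta_0$. Put
$$k_2=-2Q^2T,\qquad h_2=H\big(\zeta_0(\eta/\eta_1)\,k_2\big),\qquad g'=g_2+h_2 .$$
Then $h_2=O(\eta^{4/5})$. By (\ref{lin}) and (\ref{DH}),
$$s_{g_2+\tau h_2}=s_{g_2}+O(\eta^{6/5})\geq\tfrac12s_g\qquad(0\leq\tau\leq1),$$
provided $\eta_0$ is small. So $g'$ is isotopic to $g_2$, and clearly $g'\geq\frac12g$.

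Where $\eta\leq c\eta_1$, Lemma \ref{linear} gives
$$\Ric_{g'}=T+\Ric'(Hk_2)+O(\eta^{6/5})=O(\eta).$$
Everywhere else $|\Ric_{g'}|\leq C\leq C\eta/\eta_1$ in the rescaled chart. Since the rescaled scalar curvature is at least $\eta/2$, the metric $g'$ is pinched as claimed.
\end{proof}

\section{The Proofs of Theorem A and the Corollaries}

\begin{proof}[Proof of Theorem A]
Apply Proposition \ref{stageone}, and then Proposition \ref{stagetwo} with $\eta_0$ depending only on $n$. Every metric used is $G$-invariant, and no constant $C$ depends on $M$, $G$ or $g_0$. Part (ii.) survives the second stage because $s_{g'}\cdot g'\geq\frac14s_g\cdot g$.
\end{proof}

\begin{proof}[Proof of Corollary C]
B\"ar and Hanke \cite{BH} show that such a metric can be deformed to a psc-metric whose double is smooth. Apply Theorem A to the double, with $G$ generated by the reflection. The fixed set of an isometry is totally geodesic.
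\end{proof}

\begin{proof}[Proof of Corollary D]
If $M$ has a metric with $s\geq0$, then by Bourguignon's theorem either that metric is Ricci flat or $M$ has a psc-metric. In the second case apply Theorem A. The converse is trivial. Finally, a $C_n$-pinched psc-metric satisfies $s_g\,g-k\,\Ric_g>0$ for $0<k<1/C_n$.
\end{proof}

\section{The Proof of Theorem B}\label{bdy}

Now $n=\dim W$, and $g$ is the boundary metric. Constants $C_g,c_g$ depend only on $(X,g)$. We run the previous argument on the double of $W$, arranging that the conformal factor is harmonic on a long collar. It will then be almost constant near the boundary.

\subsection{Preparing the collar}
Fix a smooth function $\varphi(t)$ which vanishes for $|t|\leq1$ and equals $1$ for $|t|\geq3/2$. For a positive harmonic function $v$ on $X\times(-T,T)$, let $\bar v$ be its mean over $X\times\{0\}$, taken on each component. A positive harmonic function on a complete connected cylinder $X'\times\R$ is constant. By the Harnack inequality and compactness, $v/\bar v$ therefore tends to $1$ in $C^2(X\times[-2,2])$ as $T\to\infty$, uniformly in $v$. So we may fix $T\geq3$, depending only on $g$, such that for all $v$ the metric
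\begin{equation}\label{flatten}
\big(\bar v+\varphi\,(v-\bar v)\big)^{4/(n-2)}(g+dt^2)
\end{equation}
is psc and $C_g$-pinched on $X\times[-2,2]$. Fix also a constant scale $r_0\leq10^{-3}$ for the cylinder $X\times\R$.

Let $h\in\Riem^+(W,X)_g$. Attaching a cylinder of any length and pulling back to $W$ does not change its path component \cite[Section 6.1]{Walsh}. Let $g_0$ be the double of such a lengthened metric, and let $G$ be generated by the reflection. On the collar let $t$ be the $g_0$-distance from $X$. Off the collar put $t=\infty$.

Choose a constant $r_1<\min\{r_0,\min s_h\}$ which is a scale for $g_0$. This can be done independently of the length of the collar. Put
$$r_*=\max\big\{r_1,\ r_0\exp\big(-(t-T-5)_+/(q+1)\big)\big\},\qquad m=r_*^{q+1},$$
and make the collar extend at least one unit into the set where $r_*=r_1$. Then $r_*$ is a scale for $g_0$, and $|d\log m|_{g_0}\leq1$.

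\subsection{The deformation}
We call $(\gamma,r)$ admissible if it satisfies the conditions of section \ref{weak} and, in addition,
$$\gamma=g_0\ \text{ on }\{t\leq T+3\},\qquad r=r_0\ \text{ on }\{t\leq T+2\}.$$
The initial pair is $(g_0,r_*)$. By (\ref{tether}), a chart has $g_0$-radius at most $2r_0$. So $m$ changes by a factor less than $3$ on each chart.

Let $V^m$ be the integral (\ref{V}) with an extra factor $m(y)$. It is comparable to $mr^{-q}$ and obeys the corresponding derivative bounds. Let $\omega(t)$ be a fixed cutoff, equal to $1$ for $t\leq T$ and to $0$ for $t\geq T+1$. We define $\delta$ and $u>0$ as the first eigenvalue and eigenfunction of
$$(L_\gamma-\omega s_g)u=\delta(1-\omega)V^mu .$$
The function $u$ is harmonic on $\{t<T\}$. For the initial pair, $V^m\leq Cr_*\leq C_gs_{g_0}$, so $\delta\geq c_g$. As before, we consider only pairs for which $\delta$ is at least its initial value.

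In place of (\ref{apriori}) we have $\delta mr^{2-q}\leq C$ on $\{t\geq T+\frac32\}$. Evaluating at $t=T+2$ gives $\delta\leq C_g$, and again $r$ is bounded below independently of the pair. Put $U=\omega s_g+\delta(1-\omega)V^m$. In each chart $r^2U\leq C_g$, and the derivatives of $\log U$ are bounded by $C_g$. So (\ref{harnack}) holds with constant $C_g$. Lemma \ref{tail} holds with the weight $m$, by our choice of $q$.

We make moves only at points $x$ with $t(x)\geq T+4$. Such a move leaves $\gamma$ unchanged on $\{t\leq T+3\}$. It leaves $r$ unchanged on $\{t\leq T+2\}$, because $r_0<1/100$ in the formula for $r_\tau$. The proofs of Lemma \ref{move} and Proposition \ref{stageone} now apply with $V^m$ in place of $V$, and with $E_\tau=s_{g_\tau}-u^{-4/(n-2)}U_\tau$.

After finitely many moves, (\ref{critical}) holds at all these points, with right side $C_g\delta\,m(x)r(x)^{n-q}u(x)^2$. Define $\rho=c_1V^{-1/q}u^{2/(n-2)}$ as before, with $c_1$ now depending on $g$. Then $\eta$ is comparable to $r^2U$. On $\{t\leq T+4\}$ this is at least $c_g$, so the weak bound on $\Ric$ is automatic there. Hence $u^{4/(n-2)}\gamma$ is weakly $C_g$-pinched.

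Apply Proposition \ref{stagetwo}, taking $\eta_0=\eta_0(g)$ so small that the isotopy is constant on $\{t\leq T+2\}$. We obtain a $C_g$-pinched metric $g'$ on the double.

\subsection{Recovering the product structure}
Along the path of metrics $\gamma$ used above, the operator $L_\gamma-\omega s_g$ is positive. So
$$v=(L_\gamma-\omega s_g)^{-1}(1-\omega)$$
is positive, invariant and continuous in $\gamma$. It satisfies $L_\gamma v>0$ and is harmonic on $\{t<T\}$. For fixed $\gamma$, the positive invariant functions with these last two properties form a convex set. This set contains $1$ at the start of the path and $u$ at its end.

We therefore have an invariant isotopy from $g_0$ to $g'$, every member of which has the form $v^{4/(n-2)}(g+dt^2)$ on $\{t<T\}$, with $v$ harmonic. Modify each member as in (\ref{flatten}) and restrict to $W$. The resulting psc-metrics equal $\bar v^{4/(n-2)}(g+dt^2)$ near the boundary.

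Finally, attach a further cylinder on which the conformal factor passes from $\bar v$ to $1$, as a function of $t$ on each component, and then remains $1$ for a unit length. We use one length for the whole compact path. If this length is large, the first two derivatives of the logarithm of the factor are as small as we wish. The metric on the new cylinder is then psc and $C_g$-pinched.

Pulling back to $W$ gives a path in $\Riem^+(W,X)_g$. It starts at $h$ with a lengthened collar and ends at a $C_g$-pinched metric. This completes the proof of Theorem B.\qed

\end{document}
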